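\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{qu*}{Question}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}
\def\Wh{\operatorname{Wh}}
\def\ad{\operatorname{ad}}
\def\diam{\operatorname{diam}}
\def\rank{\operatorname{rank}}

\title[Displacements on hyperbolic spaces]{Displacements of automorphisms of free groups on hyperbolic spaces: twists, projections and a question of Bestvina}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

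\begin{abstract}
An element of $\Out(F_n)$ is \emph{virtually loxodromic} if one of its powers is loxodromic for an action of a finite index subgroup on a hyperbolic space. Exponentially growing elements have this property, and Bestvina asked whether all elements of infinite order do. We answer his question in every rank: they do if and only if $n\leq 3$.

For $n\geq 4$ the Nielsen automorphisms are counterexamples. More generally, an automorphism of $F_{n-2}$, extended to $F_n$ by the identity, is virtually loxodromic exactly when it grows exponentially. In the other direction, we define twisting projections between non-separating free splittings and prove that they satisfy the projection axioms. For every $n\geq 3$ this gives actions on quasi-trees in which certain Dehn twists are loxodromic, and it supplies the missing case in rank three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

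\subsection{Overview}

An outer automorphism $\phi$ of the free group $F_n$ acts on Outer space, and the infimum of its multiplicative Lipschitz displacement is a number $\lambda(\phi)\geq 1$. Francaviglia and Martino \cite{FM} proved that this infimum is attained in the simplicial bordification, and they identify it with the largest Perron--Frobenius eigenvalue of a relative train track map. Thus $\lambda(\phi)>1$ exactly when $\phi$ grows exponentially. A polynomially growing automorphism has translation length zero on Outer space, even though it is undistorted in $\Out(F_n)$ if it has infinite order \cite{Al}.

Dehn twists behave in the same way on Teichm\"uller space, and for surfaces there is a remedy. Bestvina, Bromberg and Fujiwara \cite{BBF} assemble the curve graphs of subsurfaces, annuli included, into finitely many hyperbolic spaces. A finite index subgroup of the mapping class group acts on each of them, and its orbits in the product are quasi-isometrically embedded. In his ICM address, Bestvina singles out the following as the key question for anyone hoping to treat $\Out(F_n)$ by such methods.

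\begin{qu*}[{\cite[Section 5.6, Question (1)]{Be}}]
Let $\phi\in\Out(F_n)$ have infinite order. Does some finite index subgroup of $\Out(F_n)$ act isometrically on a hyperbolic space with a positive power of $\phi$ loxodromic?
\end{qu*}

When this happens we call $\phi$ \emph{virtually loxodromic}. Bestvina and Feighn \cite{BF} proved that exponentially growing automorphisms are virtually loxodromic, so the question is about the case $\lambda(\phi)=1$. We study that case, with no assumption of properness on the spaces or on the actions.

\subsection{Anticipating the results}

Our main result answers the question for every $n$.

\begin{thm*}[Theorem~\ref{main}]
All infinite order elements of $\Out(F_n)$ are virtually loxodromic if and only if $n\leq 3$. For $n\geq 4$, the Nielsen automorphism $a_1\mapsto a_2a_1$ is not virtually loxodromic.
\end{thm*}

Both directions rest on a study of twists. Write $F_n=A*\langle a_1,\dots,a_k\rangle$, where the $a_i$ are part of a basis and $A\neq 1$. The \emph{twist group of corank $k$} is the subgroup $\mathcal T_k\leq\Out(F_n)$ given by the automorphisms $a_1\mapsto wa_1$, for $w\in A$, which fix $A$ and the other $a_i$. Its behaviour is governed by $k$.

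\begin{thm*}[Theorems~\ref{highcorank} and~\ref{corankone}]
Let $n\geq 3$, and consider actions of finite index subgroups $G\leq\Out(F_n)$ on hyperbolic spaces.
\begin{enumerate}
\item If $k\geq 3$, then $\mathcal T_k\cap G$ never contains a loxodromic element.
\item If $k=2$ and $\mathcal T_k\cap G$ contains a loxodromic element, then it fixes two points at infinity.
\item If $k=1$, there is an action on a quasi-tree in which $\mathcal T_k\cap G$ contains independent loxodromic elements. In this action the twist by $w$ is loxodromic exactly when $w$ lies in no proper free factor of $A$.
\end{enumerate}
\end{thm*}

The negative part extends to polynomial growth of any degree. Once two generators are left untouched, the Lipschitz displacement decides the matter completely.

\begin{thm*}[Theorem~\ref{stable}]
Let $F_n=A*B$ with $\rank B\geq 2$, and let $\phi$ be represented by an automorphism that preserves $A$ and is the identity on $B$. Then $\phi$ is virtually loxodromic if and only if $\lambda(\phi)>1$. If $\lambda(\phi)=1$, its orbits grow at most logarithmically in every action as above.
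\end{thm*}

This is false for $\rank B=1$ (Remark~\ref{sharp}). It follows that for $n\geq 4$ the embedding theorem of \cite{BBF} has no analogue for $\Out(F_n)$, whichever hyperbolic spaces one uses (Corollary~\ref{noproduct}).

The positive part comes from a family of projections. To each oriented non-separating free splitting we attach a quasi-tree, which records where the edge of the splitting is attached to its vertex group. Every other non-separating splitting projects to a bounded subset of this quasi-tree. Section~\ref{secproj} proves the Behrstock inequality and the other axioms of \cite{BBF} for these projections.

One case of twists is not settled here. For $n\geq 4$ we do not decide whether the twist by $w$ can be virtually loxodromic when the smallest free factor containing $w$ has corank exactly two. In particular we do not classify all virtually loxodromic elements.

\begin{rem*}[Connection with earlier work]
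The relations among twists used in Section~\ref{secneg}, and their conflict with Euclidean geometry, are those by which Gersten \cite{Ge} and Bridson \cite{Br} obstruct semisimple actions on CAT(0) spaces. What we add is that the same conflict arises for arbitrary hyperbolic actions of finite index subgroups. Button \cite{Bu} obtained an obstruction for products of locally finite hyperbolic graphs.

Our projections are related to the subfactor projections of \cite{BF}, the submanifold projections of \cite{SS,HH}, the relative twisting of Clay and Pettet \cite{CP}, and the corank one retraction of Handel and Mosher \cite{HM}. The quasi-tree of Section~\ref{secP} is a variant of a construction of Genevois and Horbez \cite{GH}. The proof of the Behrstock inequality is modelled on Leininger's argument for surfaces \cite{Mg}. In rank three we also use the representations of Grunewald and Lubotzky \cite{GL}.
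\end{rem*}

\section{Setting, notation, and general definitions}

\subsection{Isometries of hyperbolic spaces}

Hyperbolic spaces are geodesic and Gromov hyperbolic, and actions are isometric. The \emph{translation length} of an isometry $g$ is $\ell(g)=\lim_m d(x,g^mx)/m$, and $g$ is \emph{loxodromic} if $\ell(g)>0$. Two loxodromics are \emph{independent} if they have no common fixed point at infinity. We use two standard facts.

\begin{enumerate}
\item[(H1)] If an abelian group acts on a hyperbolic space, then $\ell=|\beta|$ for a homomorphism $\beta$ to $\R$.
\item[(H2)] For each hyperbolic space there is $c$ with the following property. If none of $g,h,gh$ is loxodromic, then $\min\{d(x,gx),d(x,hx)\}\leq 2(gx|hx)_x+c$ for all $x$ \cite[Chapter 9, Lemme 2.3]{CDP}.
\end{enumerate}
For (H1), suppose there is a loxodromic element. The group fixes both of its endpoints, so $\ell$ is the absolute value of the homogeneous Busemann quasimorphism \cite[Section 3]{CCMT}. On an abelian group a homogeneous quasimorphism is a homomorphism.

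\subsection{Automorphisms}

We write $F=F_n$ and $\ad(g)$ for the automorphism $h\mapsto ghg^{-1}$. When an automorphism is defined by a formula, basis elements that are not mentioned are fixed. An element of $\Out(F)$ is \emph{null} if it is not virtually loxodromic.

\begin{thm}[{\cite{BF}}]\label{BFthm}
Every exponentially growing element of $\Out(F)$ is virtually loxodromic.
\end{thm}

\begin{thm}[Triangular representatives {\cite{BFH1,BFH2}}]\label{triangular}
A polynomially growing outer automorphism has a positive power represented by a homotopy equivalence $f$ of the following kind. The graph has no vertex of valence one, $f$ fixes its vertices, and its edges can be ordered $E_1,\dots,E_N$ so that $f(E_i)=u_iE_iv_i$, where $u_i,v_i$ are closed paths in $E_1\cup\dots\cup E_{i-1}$, possibly trivial.
\end{thm}

If $F=A*\langle a\rangle$, the elements $a'$ with $F=A*\langle a'\rangle$ are exactly those of $Aa^{\pm1}A$ (see \cite[Section 3.2]{BFH1}).

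\subsection{Free splittings and walls}

Let $H$ be a non-abelian free group of finite rank. A \emph{free splitting} of $H$ is a minimal action on a simplicial tree, not a point, without inversions and with trivial edge stabilisers. It is \emph{one-edge} if there is a single orbit of edges. The vertex stabilisers of a one-edge splitting are non-trivial proper free factors.

A free splitting is a collapse of a free action on a locally finite tree. Hence each of its edges cuts $\partial H$ into two non-empty clopen sets, the \emph{sides} of the edge. A partition of $\partial H$ arising in this way is a \emph{wall} of $H$. We identify edges with their walls; collapsing other orbits of edges does not change the wall.

A wall \emph{splits} a subset of $\partial H$ if the subset meets both sides. Two walls \emph{cross} if each splits both sides of the other. The following properties of a free splitting $S$ are standard.

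\begin{enumerate}
\item[(S1)] Edges of $S$ do not cross each other. The nested sides met along an infinite ray of $S$ intersect in one point.
\item[(S2)] An edge separates the fixed points $g^{\pm}\in\partial H$ of $g\neq1$ if and only if $g$ is hyperbolic in $S$ and the edge lies on its axis. Every segment of $S$ lies on some axis.
\item[(S3)] Let $B\leq H$ be finitely generated and non-abelian, with no fixed point in $S$. Its minimal subtree $S^B$ is a free splitting of $B$. The edges of $S^B$ are the edges of $S$ that split $\partial B$, and their walls in $\partial B$ are obtained by restriction.
\end{enumerate}

A non-trivial element of $H$ is \emph{simple} if it lies in a proper free factor, and \emph{filling} otherwise. An element with translation length one in a one-edge free splitting is a stable letter, so it is primitive.

Let $T$ be the Cayley tree of a basis $X$, and let $J\subseteq T$ be a subtree. The \emph{Whitehead graph} $\Wh(J)$ has vertex set $X^{\pm1}$. It joins $x$ to $y\neq x$ when $J$ contains $[px,py]$ for some vertex $p$. We call it \emph{2-connected} if it is connected and has no cut vertex.

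\begin{thm}[Whitehead {\cite{Wh,St}}]\label{whitehead}
The Whitehead graph of the axis of a simple element is not 2-connected in any basis. That of a filling element is 2-connected in some basis.
\end{thm}

\subsection{Quasi-trees of spaces}

Let $\{P_\sigma\}_{\sigma\in\mathbf Y}$ be geodesic spaces, with non-empty sets $\pi_\sigma(\tau)\subseteq P_\sigma$ given for $\tau\neq\sigma$. Put $d_\sigma(\tau,\omega)=\diam(\pi_\sigma(\tau)\cup\pi_\sigma(\omega))$. This satisfies the triangle inequality.

\begin{thm}[{\cite[Theorems A and B]{BBF}}]\label{BBFthm}
Suppose that the $P_\sigma$ are isometric to a fixed quasi-tree, and that there is $\theta$ such that:
\begin{enumerate}
\item[(P0)] $\diam\pi_\sigma(\tau)\leq\theta$ for all $\tau\ne\sigma$;
\item[(P1)] $\min\{d_\sigma(\tau,\omega),d_\tau(\sigma,\omega)\}\leq\theta$ for all distinct $\sigma,\tau,\omega$;
\item[(P2)] for all $\tau\neq\omega$, only finitely many $\sigma$ have $d_\sigma(\tau,\omega)>\theta$.
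\end{enumerate}
Then there is a quasi-tree $\mathcal C$ in which each $P_\sigma$ embeds isometrically. Any isometric action on $\bigsqcup P_\sigma$ that permutes the spaces and respects the projections extends to $\mathcal C$.
\end{thm}

\section{Euclidean properties of translation lengths}\label{secneg}

A finite index subgroup of $\Out(F)$ contains a normal one of finite index. So we fix a normal finite index subgroup $G\leq\Out(F)$ acting on a hyperbolic space. Extend $\ell$ to $\Out(F)$ by $\ell(\phi)=\ell(\phi^k)/k$, where $k>0$ and $\phi^k\in G$. The extension is invariant under conjugation by $G$. Set
$$Q(\phi)=\sum_{\gamma G\in\Out(F)/G}\ell(\gamma^{-1}\phi\gamma)^2 .$$
An element $\phi$ is null if and only if $Q(\phi)=0$ for every choice of $G$ and of the action.

\begin{lem}\label{quadratic}
The function $Q$ is invariant under conjugation in $\Out(F)$. On an abelian subgroup, it is a finite sum of squares of homomorphisms to $\R$. In particular, a product of commuting null elements is null.
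\end{lem}
\begin{proof}
Conjugation permutes the terms of the sum. Given an abelian subgroup, apply (H1) to the intersection of each of its conjugates with $G$. The resulting homomorphisms extend by $\beta(\phi)=\beta(\phi^k)/k$.
\end{proof}

Consequently, commuting elements $s,t,u$ satisfy
\begin{equation}\label{polar}
Q(stu)=Q(st)+Q(su)+Q(tu)-Q(s)-Q(t)-Q(u).
\end{equation}

\begin{prop}[Null twists]\label{nulltwists}
Let $z\in A$.
\begin{enumerate}
\item If $F=A*\langle a_1,a_2,a_3\rangle$, then $a_1\mapsto za_1$ is null.
\item If $F=A*\langle a,c\rangle$, then $a\mapsto zaz^{-1}$, $c\mapsto zcz^{-1}$ is null.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The three twists $t_i:a_i\mapsto za_i$ commute and are conjugate. The product $t_1t_2$ fixes $a_1^{-1}a_2$. In the basis where this element replaces $a_2$ it has the form of $t_1$, so it is conjugate to $t_1$. The same holds for $t_1t_3$ and $t_2t_3$, and for $t_1t_2t_3$, which fixes $a_1^{-1}a_2$ and $a_1^{-1}a_3$. So \eqref{polar} reads $q=3q-3q$, where $q=Q(t_1)$.

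(2) Consider the four commuting twists
$$l_a:a\mapsto za,\qquad r_a:a\mapsto az^{-1},\qquad l_c:c\mapsto zc,\qquad r_c:c\mapsto cz^{-1}.$$
Inverting and exchanging letters shows that they are conjugate; let $q$ be their common value of $Q$. As in (1), the product of a twist of $a$ and a twist of $c$ is conjugate to $l_a$. Two such twists therefore have inner product $-q/2$ for the bilinear form associated with $Q$.

The product $l_ar_al_c$ fixes $c^{-1}ac$, so it too is conjugate to $l_a$. By \eqref{polar}, $q=Q(l_ar_a)+2q-3q$. Thus $Q(l_ar_a)=2q$, and likewise $Q(l_cr_c)=2q$. Finally,
$$Q(l_ar_al_cr_c)=2q+2q+2\cdot4\cdot(-q/2)=0.\qedhere$$
\end{proof}

\begin{thm}[Twist groups of corank at least two]\label{highcorank}
If $k\geq3$, every element of $\mathcal T_k$ is null. If a finite index subgroup $G$ acts on a hyperbolic space and $\mathcal T_2\cap G$ contains a loxodromic, then $\mathcal T_2\cap G$ fixes two points at infinity.
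\end{thm}
\begin{proof}
The first claim is Proposition~\ref{nulltwists}(1), with the extra generators absorbed into $A$.

For the second, suppose that $l_a$ is loxodromic, in the notation of the last proof. Since $l_ar_al_cr_c$ is null, (H1) shows that one of $r_a,l_c,r_c$ has a loxodromic power in $G$. That power commutes with all of $\mathcal T_2$, so $\mathcal T_2\cap G$ fixes its two endpoints.
\end{proof}

An automorphism of higher polynomial growth is not a product of commuting twists. To deal with it we need a quantitative statement.

\begin{lem}[Logarithmic orbits]\label{logorbits}
Let a finitely generated group $H$ act on a hyperbolic space with no loxodromic element. For each point $x$ there is $C$ such that $d(x,hx)\leq C\log(2+|h|)$ for all $h\in H$, where $|h|$ is the word length.
\end{lem}
\begin{proof}
By (H2), all $g,h\in H$ satisfy
$$d(x,g^{-1}hx)=d(x,gx)+d(x,hx)-2(gx|hx)_x\leq\max\{d(x,gx),d(x,hx)\}+c .$$
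So the largest displacement of an element of length at most $2^j$ increases by at most $c$ when $j$ increases by one.
\end{proof}

\begin{thm}[The criterion in the stable range]\label{stable}
Let $F=A*B$ with $\rank B\geq2$, let $\Phi\in\Aut(A)$, and let $\phi\in\Out(F)$ be the class of $\Phi*\mathrm{id}_B$. Then $\phi$ is virtually loxodromic if and only if $\lambda(\phi)>1$.

If $\lambda(\phi)=1$ and a finite index subgroup $G$ acts on a hyperbolic space, then $d(x,\phi^mx)=O(\log m)$ as $m\to\infty$ with $\phi^m\in G$.
\end{thm}
\begin{proof}
By Theorem~\ref{BFthm} it suffices to prove the last claim. We may assume that $G$ is normal and that $\rank B=2$. We may also assume $\rank A\geq 2$, as otherwise $\phi$ has finite order, and we may replace $\Phi$ by a power.

The outer class of $\Phi$ grows polynomially. So $\Phi=\ad(h)\circ f_*$, where $h\in A$ and $f$ is a map as in Theorem~\ref{triangular} on a graph $Y$ with $\pi_1(Y)=A$. Form a graph $\widehat Y$ with fundamental group $F$ by attaching a rose for $B$ at the base vertex of $Y$. We define finitely many finitely generated subgroups of $\Out(F)$ consisting of null elements.

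The first is $H_0=\{\ad(w)*\mathrm{id}_B: w\in A\}$. Up to an inner automorphism, its elements are those of Proposition~\ref{nulltwists}(2).

Next, let $E$ be an oriented edge of $Y$ with initial vertex $y$. Let $C$ be the component containing $y$ of the complement in $Y$ of the open edge $E$. Let $H_E$ be the group given by the maps $E\mapsto zE$ of $\widehat Y$, for $z\in\pi_1(C,y)$. As $Y$ has no vertex of valence one, $\rank\pi_1(C)\leq\rank A-1=n-3$. Choose a maximal tree of $\widehat Y$ that contains a maximal tree of $C$, and that avoids $E$ if $E$ is non-separating. Use the associated basis of $\pi_1(\widehat Y,y)$, in which $\pi_1(C,y)$ is spanned by a subset.

If $E$ is non-separating, the map is $a\mapsto za$ for one basis element $a\notin\pi_1(C,y)$. If $E$ is separating, it is $a\mapsto zaz^{-1}$ for all basis elements on the far side of $E$, which is a product of commuting twists by $z$. In both cases it is null, by Proposition~\ref{nulltwists}(1) and Lemma~\ref{quadratic}.

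Now fix $m>0$. We have $f^m(E_i)=u_i^{(m)}E_iv_i^{(m)}$, where $u_i^{(m)},v_i^{(m)}$ are closed paths in $E_1\cup\dots\cup E_{i-1}$. By induction on $i$, their lengths are bounded by a polynomial in $m$. Let $t_i$ agree with $f^m$ on $E_i$ and be the identity on the other edges. Then $f^m=t_N\circ\dots\circ t_1$, and $t_i$ is the product of an element of $H_{E_i}$ and an element of $H_{\overline{E_i}}$. Moreover
$$\Phi^m=\ad\big(h\,f_*(h)\cdots f_*^{m-1}(h)\big)\circ f_*^m ,$$
and the conjugating element has polynomial length. Therefore $\phi^m=h_1\cdots h_{2N+1}$, where each $h_j$ lies in one of the groups above and has word length there bounded by a polynomial in $m$.

Write $h_j=g_js_j$, where $g_j$ lies in the intersection of that group with $G$, and $s_j$ lies in a fixed finite transversal. Then
$$\phi^m=g_1\,(s_1g_2s_1^{-1})\,(s_1s_2g_3s_2^{-1}s_1^{-1})\cdots(s_1\cdots s_{2N+1}).$$
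If $\phi^m\in G$, the last factor lies in a fixed finite subset of $G$. Each other factor has polynomial word length in one of finitely many finitely generated subgroups of $G$, none of which contains a loxodromic. Lemma~\ref{logorbits} and the triangle inequality finish the proof.
\end{proof}

\begin{cor}\label{noproduct}
Let $n\geq4$ and let $G\leq\Out(F_n)$ have finite index. No diagonal action of $G$ on a finite product of hyperbolic spaces has quasi-isometrically embedded orbits. In particular, $\Out(F_n)$ does not have property (QT) of \cite{BBF2}, even virtually.
\end{cor}
\begin{proof}
A Nielsen automorphism generates an undistorted subgroup \cite{Al}. By Theorem~\ref{stable}, its orbits in the product grow at most logarithmically.
\end{proof}

\section{The quasi-tree of a free group}\label{secP}

In this section $A$ is a free group of finite rank at least two. We build a quasi-tree with an action of $\Aut(A)$ in which inner automorphisms by filling elements are loxodromic.

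\begin{defn}[The graph $P(A)$]
The vertices of $P(A)$ are the walls of $A$ and the simple elements of $A$. Neither is taken up to conjugacy. Two walls are adjacent if they cross. A wall and a simple element $g$ are adjacent if the wall separates $g^+$ from $g^-$. We write $d$ for the path metric.
\end{defn}

The group $\Aut(A)$ acts on $P(A)$, and $A$ acts through its inner automorphisms.

Fix a Cayley tree $T$ of $A$. To each vertex $O$ of $P(A)$ we attach a subtree $K(O)\subseteq T$, in an $A$-equivariant way. For a simple element it is the axis. For a wall with sides $U,U^c$ it is the intersection of the convex hulls of $U$ and $U^c$ in $T$. This intersection is finite because $U$ is clopen. If it is empty, the two hulls are joined by a single edge, whose wall is $O$; we then let $K(O)$ be that closed edge.

For a wall $O$, the definition gives two properties:
\begin{itemize}
\item an edge of $T$ lies in $K(O)$ if and only if it crosses $O$ or equals $O$;
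\item $O$ does not split the set of ends of any component of $T\setminus K(O)$.
\end{itemize}

\begin{lem}\label{intersect}
If $O,O'$ are adjacent, then $K(O)\cap K(O')\neq\emptyset$. Conversely, if $K(O)\cap K(O')\neq\emptyset$, then $d(O,O')\leq 6$.
\end{lem}
\begin{proof}
Suppose that the subtrees are disjoint and that $O$ is a wall. Then $K(O')$ lies in a component $C$ of $T\setminus K(O)$, and $O$ does not split $\partial C$. If $O'$ is an element, it is therefore not adjacent to $O$. If $O'$ is a wall, define $C'$ symmetrically. Then $\partial A=\partial C\cup\partial C'$ is covered by one side of $O$ and one side of $O'$, so the walls do not cross.

For the converse, let $p$ be a vertex in both subtrees. Any two edges $[p,px]$ and $[p,py]$ lie on the axis of the simple element $pyx^{-1}p^{-1}$, so they are at distance at most $2$. It remains to see that $O$ is within distance $2$ of some edge at $p$. This is clear if $K(O)$ contains such an edge. Otherwise $K(O)=\{p\}$ and $O$ is a wall that partitions the directions at $p$. Choose $x,y$ on opposite sides. Then $pyx^{-1}p^{-1}$ is adjacent both to $O$ and to $[p,px]$.
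\end{proof}

\begin{lem}\label{notblocking}
For each vertex $O$ of $P(A)$, the graph $\Wh(K(O))$ is not 2-connected.
\end{lem}
\begin{proof}
For elements this is Theorem~\ref{whitehead}. Let $O$ be a wall with sides $U,U^c$. We may assume that $K(O)$ has at least two edges and, after translating, that $1$ is a leaf of $K(O)$.

Exactly one direction $x_0$ at $1$ is split by $O$. The others are contained in $U$ or in $U^c$, and both cases occur since $1$ lies in both hulls. Suppose that $\Wh(K(O))$ joined a direction $x\subseteq U$ to a direction $y\subseteq U^c$. Then a translate of $O$ would split both $x$ and $y$, and so would cross $O$, against (S1). Hence removing $x_0$ leaves a disconnected graph.
\end{proof}

\begin{prop}[Geometry of $P(A)$]\label{geometry}
The graph $P(A)$ is a quasi-tree. Moreover:
\begin{enumerate}
\item a filling element $z$ is loxodromic on $P(A)$, and $z^k$ is independent of some $A$-conjugate of $z^k$ for every $k\neq0$;
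\item if $w$ is simple, then $d(O,w)\leq d(O,wO)+6$ for every vertex $O$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $I$ be the graph with the same vertices as $P(A)$, in which $O,O'$ are adjacent when $K(O)$ meets $K(O')$. It is connected, since the edges of $T$ are among its vertices. By Lemma~\ref{intersect} it is bi-Lipschitz to $P(A)$. Along any path in $I$ or in $P(A)$, the union of the subtrees $K(O)$ is connected.

Let $O_0,\dots,O_m$ be a geodesic in $I$, and let $0<i<m$. The subtrees $\bigcup_{j<i}K(O_j)$ and $\bigcup_{j>i}K(O_j)$ are disjoint, and $K(O_i)$ contains the bridge between them. The union of subtrees along any path from $O_0$ to $O_m$ contains that bridge, so the path comes within distance $1$ of $O_i$. By Manning's bottleneck criterion \cite[Theorem 4.6]{Mn}, $I$ is a quasi-tree.

(1) Choose $T$ so that the axis $L$ of $z$ has 2-connected Whitehead graph, and let $|z|$ be the translation length of $z$ in $T$. A segment of $L$ longer than $|z|$ has the same Whitehead graph as $L$. By Lemma~\ref{notblocking}, the projection of any $K(O)$ to $L$ has length at most $|z|$. So if $O$ is an edge of $L$, then $d(O,z^jO)\geq|j|-1$.

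Choose $h\in A$ with $hL\cap L=\emptyset$. Every path from $z^iO$ to $hz^jO$ has a vertex whose subtree meets the bridge between $L$ and $hL$. Such vertices form a bounded set, so the Gromov products of $z^iO$ and $hz^jO$ are bounded. Hence $z$ and $hzh^{-1}$ are independent, and so are their powers.

(2) The union of subtrees along a geodesic of $P(A)$ from $O$ to $wO$ contains a segment $[p,wp]$, so it meets the axis of $w$. Apply Lemma~\ref{intersect}.
\end{proof}

The last lemma of this section is our way of recognising bounded sets. An edge \emph{meets} a subtree if it has at least a vertex in it.

\begin{lem}[Bounded subtrees]\label{bounded}
\
\begin{enumerate}
\item If $w\neq1$ fixes an endpoint of an edge $\e$ of a one-edge free splitting of $A$, then $w$ is simple and $d(w,\e)\leq6$.
\item Let $J$ be a subtree of a free splitting $S$ of $A$. Suppose that $J$ contains at most $k$ edges from some orbit. Then the edges of $S$ meeting $J$ form a set of diameter at most $24(k+1)$ in $P(A)$.
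\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $y$ be the endpoint fixed by $w$, with stabiliser $C$. Choose a basis of $C$ in which $w$ is cyclically reduced. If $\e=[y,by]$ for some $b\in A$, complete it to a basis of $A$ by adding $b$. Otherwise add a basis of the stabiliser of the other endpoint. In the resulting Cayley tree, $K(w)$ and $K(\e)$ both contain $1$.

(2) Consider the components obtained by removing from $S$ the open edges of the given orbit. The subtree $J$ meets at most $k+1$ of them, and consecutive ones meet a common edge. So it suffices to bound by $24$ the diameter of the set of edges meeting one component $S_0$.

The stabiliser $C$ of $S_0$ is a non-trivial proper free factor. Any $c,c'\in C\setminus\{1\}$ satisfy $d(c,c')\leq12$, since in a Cayley tree either their axes meet or the axis of $cc'$ meets both. We claim that each edge $\e$ meeting $S_0$ is within distance $6$ of $C\setminus\{1\}$.

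If $\e$ is in the given orbit, this follows from (1). Otherwise $\e\subseteq S_0$. Collapse all edges of $S$ outside the orbit of $\e$. The image of $S_0$ is a tree on whose edges $C$ acts transitively. If $C$ contains an element that is hyperbolic on this tree, then a $C$-conjugate of it has $\e$ on its axis, and so is adjacent to $\e$. If not, $C$ fixes a vertex of this tree. By transitivity that vertex is an endpoint of $\e$, and (1) applies.
\end{proof}

\section{Projections between free splittings}\label{secproj}

For the rest of the paper $n\geq3$.

\begin{nt}
The letters $\sigma,\tau,\omega$ denote non-separating one-edge free splittings of $F$, that is, Bass--Serre trees $T_\sigma,T_\tau,T_\omega$ of decompositions $F=A*\langle a\rangle$. Each is given an $F$-invariant orientation of its edges and a base edge. Splittings are called \emph{distinct} if they differ after forgetting these data.

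For $\sigma$, we denote the base edge by $e$, its origin by $v$, and the stabiliser of $v$ by $A$. We put $P_\sigma=P(A)$. For an edge $\eta$ of $T_\sigma$ at $v$, let $H(\eta)$ be the side of $\eta$ that misses $\partial A$. Thus
$$\partial F=\partial A\sqcup\bigsqcup_\eta H(\eta).$$
The edges at $v$ form two $A$-orbits: the outgoing edges $Ae$, and the incoming ones.
\end{nt}

If $\tau$ is distinct from $\sigma$, then $A$ fixes no point of $T_\tau$. Otherwise it would equal a vertex group of $\tau$, both being free factors of rank $n-1$, and a vertex group determines the splitting.

\subsection{Definition of the projections}

Let $S$ be a free splitting of $F$ in which $A$ has no fixed point, and let $\xi\in\partial F\setminus\partial A$. Direct each edge of $S^A$ towards the side containing $\xi$. At most one edge is directed away from any vertex. There is no infinite directed ray: the sides along it would all meet $\partial A$, so by (S1) their common point $\xi$ would lie in $\partial A$. Hence all edges are directed towards one vertex, which we call $r_S(\xi)$.

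An edge of $S^A$ separates $r_S(\xi)$ from $r_S(\xi')$ if and only if it separates $\xi$ from $\xi'$. We write $r_\tau$ for $r_{T_\tau}$.

\begin{defn}[Twisting projections]
Let $\tau$ be distinct from $\sigma$, and let $\eta$ be an edge at $v$. Let $\rho_\tau(\eta)$ be the convex hull of $r_\tau(H(\eta))$ in $T_\tau^A$. Let $N_\tau(\eta)\subseteq P(A)$ be the set of edges of $T_\tau^A$ that meet $\rho_\tau(\eta)$. We define
$$\pi_\sigma(\tau)=N_\tau(e).$$
\end{defn}

Both $\rho_\tau$ and $N_\tau$ are $A$-equivariant. An edge of $T_\tau^A$ lies in $\rho_\tau(\eta)$ if and only if it splits $H(\eta)$. As it also splits $\partial A$, this happens if and only if it crosses $\eta$.

The next lemma corresponds to the existence of an innermost disc for two spheres in normal position.

\begin{lem}[Innermost edges]\label{innermost}
If $\tau$ is distinct from $\sigma$, some edge $\e_0$ of $T^A_\tau$ crosses at most one edge of $T_\sigma$ at $v$.
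\end{lem}
\begin{proof}
Let $\e$ be an edge of $T_\tau$. The edges of $T_\sigma$ that cross $\e$, if there are any, form a finite subtree: they come from $K(\e)$ in a Cayley tree of $F$ collapsing onto $T_\sigma$. If there are none, then by equivariance any $\e_0$ works. Otherwise translate a leaf of this subtree to $v$. We obtain an edge $\e_0$ of $T_\tau$ crossing exactly one edge $\nu$ at $v$. By (S3), it remains to show that $\e_0$ splits $\partial A$.

Suppose not, and let $U$ be the side of $\e_0$ that misses $\partial A$. For $\eta\neq\nu$ at $v$, the wall $\e_0$ does not split $H(\eta)$, since it splits $H(\nu)$ and does not cross $\eta$. As $\e_0$ crosses $\nu$, the set $U$ is not contained in $H(\nu)$. So $U\supseteq H(\eta)$ for some $\eta\neq\nu$.

We have $U\cap wU=\emptyset$ for all $w\in A\setminus\{1\}$. Indeed, both sets miss $\partial A$ and their walls do not cross. If they met, one would contain the other, and the closed set $U$ would contain $w^+$ or $w^-$.

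It follows that $U$ cannot meet both $H(\eta_1)$ and $H(w\eta_1)$ for $w\in A\setminus\{1\}$. One of the two, say $H(w\eta_1)$, would be contained in $U$, and $wU$ would meet it. Since there are only two $A$-orbits of edges at $v$, we conclude that
$$H(\eta)\subseteq U\subseteq H(\eta)\cup H(\nu).$$

Let $\e$ be any edge of $T_\tau$ crossing $\eta$. It splits $U$ and does not cross $\e_0$, so it has a side $U'\subseteq U$. This side is not contained in $H(\eta)$, so it meets $H(\nu)$. It does not contain $H(\nu)$, because $U$ does not. Thus $\e$ splits both $H(\eta)$ and $H(\nu)$, and so it crosses $\nu$.

Write $\nu=b\eta$ with $b\in F\setminus\{1\}$. By equivariance, an edge of $T_\tau$ that crosses $b^k\eta$ also crosses $b^{k+1}\eta$. So $\e_0$ crosses $b^k\eta$ for all $k\geq1$. These edges are pairwise distinct, which contradicts finiteness.
\end{proof}

Two splittings are \emph{compatible} if they are collapses of a common free splitting.

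\begin{cor}\label{lipschitz}
Let $\tau,\omega$ be distinct from $\sigma$. Then $\diam N_\tau(\eta)\leq48$ for each edge $\eta$ at $v$. If $\tau$ and $\omega$ are compatible, then $d_\sigma(\tau,\omega)\leq144$.
\end{cor}
\begin{proof}
By Lemma~\ref{innermost}, and since $A$ acts freely on the edges at $v$, each $\eta$ crosses at most one edge of $A\e_0$. So $\rho_\tau(\eta)$ contains at most one such edge, and Lemma~\ref{bounded}(2) gives the first claim.

For the second, let $S$ be a common refinement and fix $\xi\in H(e)$. The collapse $S^A\to T^A_\tau$ sends $r_S(\xi)$ to $r_\tau(\xi)$. The preimage of $r_\tau(\xi)$ is a subtree that omits an orbit of edges. The edges meeting it include the edges of $S^A$ at $r_S(\xi)$ and some edges of $\pi_\sigma(\tau)$, and they are within distance $24$ of each other. The same holds for $\omega$. So $d_\sigma(\tau,\omega)\leq48+24+24+48$.
\end{proof}

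\subsection{Branching}

We now give a second description of $\pi_\sigma(\tau)$, which is read in $T_\sigma$ rather than in $T_\tau$.

\begin{defn}[Branching elements]
Let $J$ be a subtree of $T_\sigma$. An edge $\eta\neq e$ at $v$ is a \emph{$J$-neighbour} if some $F$-translate of $J$ contains $e\cup\eta$. Let $D_\sigma(J)$ be the set of $w\in A\setminus\{1\}$ such that either
\begin{enumerate}
\item[(i)] $we$ is a $J$-neighbour, or
\item[(ii)] $\eta$ and $w\eta$ are both $J$-neighbours, for some incoming edge $\eta$.
\end{enumerate}
If $\tau$ is distinct from $\sigma$ and has vertex group $B$, we put $D_\sigma(\tau)=D_\sigma(T_\sigma^B)$. We call the $T_\sigma^B$-neighbours \emph{$\tau$-neighbours}.
\end{defn}

The set $D_\sigma(J)$ increases with $J$ and is unchanged when $J$ is translated. If $\eta$ is a $\tau$-neighbour, then by (S2) there is an element $g$, elliptic in $T_\tau$, with $g^-\in H(e)$ and $g^+\in H(\eta)$.

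\begin{lem}[Absence of branching]\label{nobranch}
\
\begin{enumerate}
\item If $J\subseteq T_\sigma$ is a segment with $D_\sigma(J)=\emptyset$, then $J$ is a union of two segments, each lying on the axis of an element of translation length one.
\item If $\tau$ is distinct from $\sigma$, then $D_\sigma(\tau)\neq\emptyset$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $J$ be a subtree with $D_\sigma(J)=\emptyset$. There is then at most one $J$-neighbour, and it is incoming. So there is $b\in F$, of translation length one and with $e$ on its axis, such that no edge other than $b^{-1}e$ is a $J$-neighbour. Consequently, if two edges of $J$ meet at the origin of one of them, say $ge$, then the other is $gb^{-1}e$. In particular no two edges of $J$ have the same origin.

(1) A segment with this property is a union of two coherently oriented segments, possibly degenerate. Each of them lies on a translate of the axis of $b$.

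(2) Suppose that $J=T_\sigma^B$ has $D_\sigma(J)=\emptyset$. An axis in $J$ is periodic, and no two of its edges have the same origin, so it is coherently oriented. By (S2), any two adjacent edges of $J$ are coherently oriented. This is impossible at a vertex of valence at least three. Such a vertex exists, because $B$ is non-abelian and acts with trivial edge stabilisers.
\end{proof}

\begin{lem}[Branching locates the projection]\label{locate}
Let $\tau$ be distinct from $\sigma$. Every $w\in D_\sigma(\tau)$ is simple in $A$, and $\diam(\{w\}\cup\pi_\sigma(\tau))\leq100$.
\end{lem}
\begin{proof}
Let $\e_0$ be given by Lemma~\ref{innermost}. Let $\Sigma$ be the one-edge splitting of $A$ obtained from $T_\tau^A$ by collapsing all edges outside $A\e_0$. For $\eta$ at $v$, let $I(\eta)$ be the image of $\rho_\tau(\eta)$ in $\Sigma$. It is a vertex or a closed edge, and it is an edge for at most one of the two $A$-orbits of $\eta$.

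If $\eta$ is a $\tau$-neighbour, take $g$ as above. No edge of $T_\tau$ separates $g^-$ from $g^+$, so $r_\tau(g^-)=r_\tau(g^+)$. Thus $I(\eta)$ meets $I(e)$.

We claim that there is a vertex or closed edge $I$, meeting $I(e)$, such that $I\cap wI\neq\emptyset$. In case (i) take $I=I(e)$. In case (ii), both $I(\eta)$ and $wI(\eta)$ meet $I(e)$. If $I(e)$ is a vertex, take $I=I(\eta)$. If $I(e)$ is an edge, then $I(\eta)$ is a vertex $y$ with $y,wy\in I(e)$, and we take $I=I(e)$.

There are now two possibilities. Either $w$ fixes a vertex of $I$, or $w$ has translation length one in $\Sigma$ and $I$ is an edge of its axis. In both cases $w$ is simple. By Lemma~\ref{bounded}(1), or by adjacency, $w$ is within distance $6$ of an edge of $\Sigma$ that meets $I$.

The preimage of $I\cup I(e)$ in $T_\tau^A$ is a subtree containing $\rho_\tau(e)$ and at most two edges of $A\e_0$. By Lemma~\ref{bounded}(2), the diameter in question is at most $72+6$.
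\end{proof}

\subsection{The projection axioms}

\begin{thm}[Behrstock inequality]\label{behrstock}
If $\sigma,\tau,\omega$ are pairwise distinct, then
$$\min\{d_\sigma(\tau,\omega),\,d_\tau(\sigma,\omega)\}\leq600 .$$
\end{thm}
\begin{proof}
Assume that $d_\tau(\sigma,\omega)>200$. By Lemma~\ref{locate}, applied with $\tau$ in the role of $\sigma$,
\begin{equation}\label{disjoint}
D_\tau(\sigma)\cap D_\tau(\omega)=\emptyset .
\end{equation}
We first show that every $\omega$-neighbour $\eta$ of $e$ in $T_\sigma$ satisfies
\begin{equation}\label{close}
\diam\big(N_\tau(e)\cup N_\tau(\eta)\big)\leq200\quad\text{in }P(A).
\end{equation}

Choose $g$ in a vertex group $B$ of $T_\omega$ with $g^-\in H(e)$ and $g^+\in H(\eta)$. Consider the segment
$$J=[r_\tau(g^-),r_\tau(g^+)]\subseteq T_\tau^A .$$
Every edge of $J$ separates $g^-$ from $g^+$, so it lies on the axis of $g$, and hence in $T_\tau^B$. Therefore $D_\tau(J)\subseteq D_\tau(\sigma)\cap D_\tau(\omega)$, which is empty by \eqref{disjoint}. By Lemma~\ref{nobranch}(1), $J=J_1\cup J_2$, where $J_i$ lies on the axis of an element $b_i\in F$ of translation length one in $T_\tau$.

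We check that the edges of $T_\tau^A$ meeting $J_i$ form a set of diameter at most $50$ in $P(A)$. If no two edges of $J_i$ lie in the same $A$-orbit, this follows from Lemma~\ref{bounded}(2). Otherwise, since $F$ acts freely on the edges of $T_\tau$, a non-trivial power of $b_i$ lies in $A$. As $A$ is a free factor, $b_i\in A$. Now $b_i$ is primitive in $F$, hence in $A$, so it is a vertex of $P(A)$, adjacent to every edge of $J_i$. By Lemma~\ref{bounded}(2), the edges at any one vertex are within distance $24$ of each other. This gives the bound $24+2+24$.

So the edges meeting $J$ form a set of diameter at most $100$. This set intersects both $N_\tau(e)$ and $N_\tau(\eta)$, and \eqref{close} follows from Corollary~\ref{lipschitz}.

By Lemma~\ref{nobranch}(2) we can choose $w\in D_\sigma(\omega)$. We claim that
$$\diam\big(N_\tau(e)\cup wN_\tau(e)\big)\leq400 .$$
In case (i), this is \eqref{close} for $\eta=we$. In case (ii), apply \eqref{close} to $w\eta$, and also to $\eta$ followed by translation by $w$. This shows that both $N_\tau(e)$ and $wN_\tau(e)$ are within $200$ of $wN_\tau(\eta)$.

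By Lemma~\ref{locate}, $w$ is simple and is within $100$ of all of $\pi_\sigma(\omega)$. By Proposition~\ref{geometry}(2), it is within $406$ of all of $\pi_\sigma(\tau)=N_\tau(e)$. Hence $d_\sigma(\tau,\omega)\leq600$.
\end{proof}

The remaining axiom follows formally from the last theorem and Corollary~\ref{lipschitz}, as in \cite{BBF,BF}.

\begin{lem}[Finiteness]\label{finite}
Given $\tau$ and $\omega$, any family of pairwise distinct splittings $\sigma$ with $d_\sigma(\tau,\omega)>6000$ is finite.
\end{lem}
\begin{proof}
Put $\theta=600$. There is a chain $\tau=\tau_0,\dots,\tau_k=\omega$ in which consecutive splittings are compatible. Indeed, the splittings dual to the letters of one basis are compatible, and a Nielsen move does not change the splitting dual to the letter that it modifies.

Discard from the family the finitely many splittings that occur in this chain. For each remaining $\sigma$, let $i(\sigma)$ be the least $i$ with $d_\sigma(\tau,\tau_i)>3\theta$. By Corollary~\ref{lipschitz}, $d_\sigma(\tau,\tau_{i(\sigma)})\leq4\theta$. We show that $i(\sigma)$ determines $\sigma$.

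Suppose that $\sigma,\sigma'$ are distinct and $i(\sigma)=i(\sigma')=i$. By Theorem~\ref{behrstock} we may assume that $d_{\sigma'}(\sigma,\tau)\leq\theta$. Then $d_{\sigma'}(\sigma,\tau_i)>2\theta$ and $d_{\sigma'}(\sigma,\omega)>9\theta$. Using the theorem again, $d_\sigma(\sigma',\tau_i)\leq\theta$ and $d_\sigma(\sigma',\omega)\leq\theta$. So $d_\sigma(\tau,\omega)\leq4\theta+2\theta$, a contradiction.
\end{proof}

\section{Existence of loxodromic twists and the case of rank three}

\begin{thm}[Twist groups of corank one]\label{corankone}
Let $n\geq3$ and $F=A*\langle a\rangle$. Let $G$ be the kernel of the action of $\Out(F)$ on $H_1(F;\Z/3)$. There is an action of $G$ on a quasi-tree with the following properties.
\begin{enumerate}
\item An element of $G$ of the form $a\mapsto uau'$, with $u,u'\in A$, is loxodromic if and only if $u$ is a filling element of $A$.
\item $\mathcal T_1\cap G$ contains two independent loxodromic elements.
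\end{enumerate}
In particular, $a\mapsto uau'$ is virtually loxodromic whenever $u$ or $u'$ fills $A$.
\end{thm}
\begin{proof}
Let $\sigma$ be the splitting $A*\langle a\rangle$, with base edge $e=[v,av]$ oriented away from $v$. Let $\mathbf Y$ be the $G$-orbit of $\sigma$ as an oriented splitting, and choose a base edge in each member.

An oriented splitting defines a non-zero class in $H^1(F;\Z/3)$, by counting edges with signs. Reversing the orientation changes the sign of this class, and $G$ fixes the class. So different members of $\mathbf Y$ are distinct in the sense of Section~\ref{secproj}. By Corollary~\ref{lipschitz}, Theorem~\ref{behrstock} and Lemma~\ref{finite}, the axioms (P0)--(P2) hold with $\theta=6000$. The spaces $P_\tau$ are isomorphic quasi-trees by Proposition~\ref{geometry}.

The group $F$ acts simply transitively on the edges of each $T_\tau$. So, given $\phi\in G$ and $\tau\in\mathbf Y$, exactly one automorphism in the class $\phi$ carries the base edge of $\tau$ to that of $\phi\tau$. It induces an isomorphism $P_\tau\to P_{\phi\tau}$. These isomorphisms are compatible with composition and with the projections. Theorem~\ref{BBFthm} now gives an action of $G$ on a quasi-tree $\mathcal C$ that contains $P_\sigma=P(A)$ isometrically.

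The automorphism $\Phi:a\mapsto uau'$ preserves $\sigma$ and carries $e$ to $ue$. The representative of its class that fixes $e$ is $\ad(u^{-1})\circ\Phi$, which restricts to $\ad(u^{-1})$ on $A$. So the class of $\Phi$ acts on $P_\sigma$ as $u^{-1}$ does. If $u$ is trivial or simple, it fixes a vertex. If $u$ is filling, it is loxodromic by Proposition~\ref{geometry}(1). That proposition also gives (2), since the twist by any cube lies in $G$.

For the last statement, $\Phi^3:a\mapsto u^3au'^3$ lies in $G$, and $u^3$ is filling when $u$ is. Replacing $a$ by $a^{-1}$ exchanges the roles of $u$ and $u'$.
\end{proof}

\begin{rem}\label{sharp}
Let $z$ fill $A$. The automorphism $\ad(z)*\mathrm{id}$ of $A*\langle a\rangle$ is in the outer class of $a\mapsto z^{-1}az$. It grows linearly and is virtually loxodromic. So the hypothesis $\rank B\geq2$ in Theorem~\ref{stable} cannot be weakened.
\end{rem}

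In rank three, the polynomially growing automorphisms not covered by Theorem~\ref{corankone} are detected by the homology of double covers, as in \cite{GL}.

\begin{thm}[Rank three]\label{rankthree}
Every infinite order element of $\Out(F_3)$ is virtually loxodromic.
\end{thm}
\begin{proof}
Let $F=F_3$, and let $\chi:F\to\{\pm1\}$ be a non-trivial character. A cocycle is a map $c:F\to\Q$ with $c(gh)=c(g)+\chi(g)c(h)$. It is determined by its values on a basis, which are arbitrary. The quotient $V_\chi$ of the space of cocycles by the line spanned by $\chi-1$ has dimension two.

Automorphisms that fix $\chi$ act on $V_\chi$, preserving the lattice given by the integral cocycles, and inner automorphisms act by $\pm1$. This gives a homomorphism from a finite index subgroup of $\Out(F)$ to $\mathrm{PGL}_2(\Z)$. The latter group is virtually free, so its infinite order elements are loxodromic on its Cayley graph. Hence an automorphism is virtually loxodromic if one of its powers fixes $\chi$ and acts on $V_\chi$ with infinite order.

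Let $\phi\in\Out(F)$ have infinite order. We may pass to powers freely, and by Theorem~\ref{BFthm} we may assume that $\phi$ grows polynomially. Removing the last edge from the graph of Theorem~\ref{triangular} leaves an invariant component of rank two. So $F=A*\langle a\rangle$, and a power of $\phi$ has a representative $\Phi$ with $\Phi(A)=A$ and $\Phi(a)\in AaA$.

Suppose first that $\Phi|_A$ has infinite order in $\Out(A)=\mathrm{GL}_2(\Z)$. Take $\chi$ trivial on $A$, with $\chi(a)=-1$. Restriction to $A$ is a $\Phi$-equivariant isomorphism $V_\chi\to\operatorname{Hom}(A,\Q)$. So $\Phi$ acts on $V_\chi$ with infinite order.

Otherwise, after taking a power and composing with an inner automorphism, $\Phi$ is $a\mapsto uau'$ with $u,u'\in A$. Squaring once more, we may assume that $u$ and $u'$ are squares. They are not both trivial, and after inverting $a$ if necessary, $u\neq1$. If $u$ fills $A$, Theorem~\ref{corankone} applies.

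If not, $u=y^k$ with $k\neq0$, for some basis $\{x,y\}$ of $A$. Take $\chi(x)=-1$, $\chi(y)=1$ and $\chi(a)=s\in\{\pm1\}$. Then $\Phi$ fixes $\chi$. Let $c$ and $c'$ be the cocycles with values $(0,1,0)$ and $(0,0,1)$ on $(x,y,a)$. We have
$$c'\circ\Phi=c',\qquad c\circ\Phi=c+\big(k+s\,c(u')\big)c' .$$
The number $c(u')$ does not depend on $s$, so we can choose $s$ with $k+s\,c(u')\neq0$. The class of $c'$ in $V_\chi$ is non-zero, because $\chi-1$ does not vanish on $x$. Thus $\Phi$ acts on $V_\chi$ as a non-trivial unipotent, which has infinite order.
\end{proof}

We can now answer Bestvina's question.

\begin{thm}\label{main}
All infinite order elements of $\Out(F_n)$ are virtually loxodromic if and only if $n\leq3$. For $n\geq4$, no power of a Nielsen automorphism is loxodromic in any action of a finite index subgroup of $\Out(F_n)$ on a hyperbolic space.
\end{thm}
\begin{proof}
For $n\leq2$ the group $\Out(F_n)$ is finite or virtually free. The case $n=3$ is Theorem~\ref{rankthree}. For $n\geq4$, a Nielsen automorphism has infinite order and lies in a twist group of corank $n-1\geq3$. It is null by Theorem~\ref{highcorank}.
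\end{proof}

\begin{thebibliography}{CCMT}

\bibitem[Al]{Al} E.~Alibegovi\'c, \emph{Translation lengths in $\Out(F_n)$}, Geom. Dedicata \textbf{92} (2002).

\bibitem[Be]{Be} M.~Bestvina, \emph{Groups acting on hyperbolic spaces -- a survey}, Proceedings of the ICM 2022, arXiv:2206.12916.

\bibitem[BBF1]{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[BBF2]{BBF2} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Proper actions on finite products of quasi-trees}, Ann. H. Lebesgue \textbf{4} (2021).

\bibitem[BF]{BF} M.~Bestvina and M.~Feighn, \emph{Subfactor projections}, J. Topol. \textbf{7} (2014).

\bibitem[BFH1]{BFH1} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\Out(F_n)$ I: Dynamics of exponentially-growing automorphisms}, Ann. of Math. \textbf{151} (2000).

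\bibitem[BFH2]{BFH2} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\Out(F_n)$ II: A Kolchin type theorem}, Ann. of Math. \textbf{161} (2005).

\bibitem[Br]{Br} M.~R.~Bridson, \emph{The rhombic dodecahedron and semisimple actions of $\Aut(F_n)$ on CAT(0) spaces}, Fund. Math. \textbf{214} (2011).

\bibitem[Bu]{Bu} J.~O.~Button, \emph{Groups acting purely loxodromically on products of trees or hyperbolic graphs}, preprint (2020).

\bibitem[CCMT]{CCMT} P.-E.~Caprace, Y.~Cornulier, N.~Monod and R.~Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[CP]{CP} M.~Clay and A.~Pettet, \emph{Relative twisting in Outer space}, J. Topol. Anal. \textbf{4} (2012).

\bibitem[CDP]{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. \textbf{1441}, Springer, 1990.

\bibitem[FM]{FM} S.~Francaviglia and A.~Martino, \emph{Displacements of automorphisms of free groups I: Displacement functions, minpoints and train tracks}, arXiv:1807.02781.

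\bibitem[GH]{GH} A.~Genevois and C.~Horbez, \emph{Acylindrical hyperbolicity of automorphism groups of infinitely ended groups}, J. Topol. \textbf{14} (2021).

\bibitem[Ge]{Ge} S.~M.~Gersten, \emph{The automorphism group of a free group is not a CAT(0) group}, Proc. Amer. Math. Soc. \textbf{121} (1994).

\bibitem[GL]{GL} F.~Grunewald and A.~Lubotzky, \emph{Linear representations of the automorphism group of a free group}, Geom. Funct. Anal. \textbf{18} (2009).

\bibitem[HH]{HH} U.~Hamenst\"adt and S.~Hensel, \emph{Submanifold projections and hyperbolicity in $\Out(F_n)$}, preprint (2024).

\bibitem[HM]{HM} M.~Handel and L.~Mosher, \emph{Lipschitz retraction and distortion for subgroups of $\Out(F_n)$}, Geom. Topol. \textbf{17} (2013).

\bibitem[Mg]{Mg} J.~Mangahas, \emph{Uniform uniform exponential growth of subgroups of the mapping class group}, Geom. Funct. Anal. \textbf{19} (2010).

\bibitem[Mn]{Mn} J.~F.~Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. \textbf{9} (2005).

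\bibitem[SS]{SS} L.~Sabalka and D.~Savchuk, \emph{Submanifold projection}, preprint (2012).

\bibitem[St]{St} J.~R.~Stallings, \emph{Whitehead graphs on handlebodies}, in: Geometric group theory down under, de Gruyter, 1999.

\bibitem[Wh]{Wh} J.~H.~C.~Whitehead, \emph{On certain sets of elements in a free group}, Proc. London Math. Soc. \textbf{41} (1936).

\end{thebibliography}

\end{document}
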